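\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathsf V}
\newcommand{\dd}{\mathsf d}
\newcommand{\ts}{\mathsf t}
\newcommand{\p}{\mathsf p}
\newcommand{\La}{\Lambda^{2\alpha}}

\begin{document}
\title[Unbounded energy solutions of supercritical SQG]{Unbounded solutions in the energy class for the supercritical surface quasigeostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced SQG equation with dissipation $(-\Delta)^\alpha$. For every $\alpha<\frac12$ we construct weak solutions in $L^\infty_tL^2_x\cap L^2_t\dot H^\alpha_x$ which issue from an arbitrary smooth datum and become unbounded. We also construct unbounded solutions which obey the energy inequality from the initial time. The range of $\alpha$ is sharp.
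\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For $\alpha\in(0,1)$ we consider on $\R^2\times(0,\infty)$ the surface quasigeostrophic (SQG) equation
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=-(-\Delta)^\alpha\theta,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta .
\end{equation}
Along classical solutions the quantity
\[
\mathcal E_\theta(t):=\|\theta(t)\|_{L^2}^2+2\int_0^t\|\theta\|_{\dot H^\alpha}^2\,dt'
\]
is constant. By an \emph{energy solution} we mean a distributional solution, weakly continuous in $L^2$, for which $\mathcal E_\theta$ is bounded. Every $L^2$ datum has one with $\mathcal E_\theta\le\|\theta(0)\|_{L^2}^2$ \cite{Res}.

\subsection{Main result}
We show that uniqueness and regularity both fail for energy solutions in the whole supercritical range.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,\frac12)$, $x_0\in\R^2$, $t_0\ge0$ and $\delta>0$. Let $\bar\theta\in C([0,t_0],H^\infty(\R^2))$ be a classical solution of \eqref{sqg}, possibly zero. There is an energy solution $\theta$ such that
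\begin{itemize}
\item $\theta=\bar\theta$ on $[0,t_0]$;
\item $\mathcal E_\theta(t)\le\|\theta(0)\|_{L^2}^2+\delta$ for all $t$;
\item for some $t_*\in(t_0,t_0+\delta)$, $\theta$ is essentially unbounded in every neighbourhood of $(x_0,t_*)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:ineq}
For every $\alpha\in(0,\frac12)$ there is an energy solution of \eqref{sqg} with $\mathcal E_\theta(t)\le\|\theta(0)\|_{L^2}^2$ for all $t\geq0$ which is essentially unbounded in every neighbourhood of a point $(x_0,t_*)$ with $t_*>0$.
\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
For $\alpha\in[\frac12,1)$ every energy solution satisfies
\begin{equation}\label{linf}
\|\theta(t)\|_{L^\infty}\le Ct^{-\frac1{2\alpha}}\|\theta(0)\|_{L^2}.
\end{equation}
We include the short duality argument in Appendix \ref{a:crit}.
\end{remark}

For $\alpha\ge\frac12$ smooth solutions are global \cite{KNV,CV}. For $\alpha<\frac12$ the regularity theory of weak solutions starts from \eqref{linf} \cite{CW}, and the partial regularity theorems of Colombo and Haffter \cite{CH,CH2} rest on it. The proof of \eqref{linf} uses energy inequalities for all the truncations $(\theta-\lambda)_+$. Colombo and Haffter point out in \cite[Section 3.3]{CH2} that they could not derive these from the energy inequality, so that unbounded solutions were not excluded. By Theorem \ref{thm:ineq}, the energy inequality from the initial time does not imply \eqref{linf} for any $\alpha<\frac12$.

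Non-unique solutions of negative regularity were constructed in \cite{BSV}. For the inviscid equation, \cite{DGR,IL} reached every negative H\"older exponent and \cite{BJN} reached $C_tL^{4/3+}$. The closest work is that of Dai \cite{Dai}, who obtains inviscid solutions in $C_tL^p$ for all $p<3$. For non-uniqueness with a force, see \cite{MS}. To our knowledge, no earlier construction reaches the energy class of the unforced equation throughout the supercritical range.

\subsection{A control theorem}
Both theorems follow from the fact that a localized bump can be created or erased at a bounded cost. Below, $s=s(\alpha)$ is a large non-integer, and $\X$ is the space of $\Theta\in H^3(\R^2)$ for which
\[
\|\Theta\|_\X:=\|\Theta\|_{C^{s+2}}+\|\nabla^\perp(-\Delta)^{-1/2}\Theta\|_{C^{s+2}}<\infty .
\]
A function is \emph{balanced} if it is orthogonal to $1,x_1,x_2,|x|^2$. For the equation with dissipation $\nu(-\Delta)^\alpha$, the integral in $\mathcal E$ carries a factor $\nu$.

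\begin{theorem}\label{thm:control}
Let $\alpha\in(0,\frac12)$ and $\delta>0$, and let $f\in C_c^\infty(\R^2)$ be balanced. There are $\nu_0,A>0$ and $\tau\in(0,\delta)$ such that the following holds. If $0<\nu\le\nu_0$ and $\|\Theta\|_\X\le1$, the equation with dissipation $\nu(-\Delta)^\alpha$ has a weak solution $\theta\in C([0,\tau],L^2)$ with
\[
\theta(0)=\Theta+f,\qquad\theta(\tau)\in\X,\qquad\|\theta(\tau)-\Theta\|_{L^\infty}\le\delta .
\]
Moreover $\theta=\Xi+v$, where $v(\tau)=0$, $\mathcal E_\Xi^{1/2}\le\|\Theta\|_{L^2}+\delta$ and $\sup_t\|v\|_{L^2}^2+\int_0^\tau\|v\|_{\dot H^\alpha}^2\,dt\le A$.
\end{theorem}

The proof replaces a jump in time of a piecewise classical solution by many jumps at finer scales. It is related to convex integration with temporal intermittency \cite{BCV,CL} and with slowly growing frequencies \cite{BMNV}. Its ingredients are the following.
\begin{itemize}
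\item \emph{Thin rings.} A layer of width $\eps$, height $1/\eps$ and zero mean along a closed curve has $L^1$ norm of order one. On large scales it acts like a string under constant compression, and it accumulates a line density proportional to the derivative of its curvature. Creating and erasing the ring are problems of the original type at scale $\eps$. Their cost in $L^2_t\dot H^\alpha_x$ is smaller by a factor $\eps^{1-2\alpha}$. Concentrated waves along closed curves, which descend from the Mikado flows of \cite{DS}, are also used in \cite{Dai}.
\item \emph{A slow manifold.} The ring must survive about $\eps^{-2}$ of its own turnover times. We construct it to arbitrary order, in the spirit of almost-sharp fronts \cite{FR} and of Kreiss's preparation of data \cite{Kr}. Its instabilities are suppressed by tiny jumps, which are again problems of the original type.
\item \emph{One group of rings at a time.} Acting on all rings at once would multiply the energy by $1/\eps$ in each generation. We visit them in turn.
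\item \emph{Non-locality.} We never cancel the far field of the construction. We only require that the final state is the one produced by a band-limited, localized force with zero total impulse.
\end{itemize}

\subsection{What remains open}
Our solutions leave smooth states by drawing energy from infinitely small scales. They therefore violate the energy inequality between suitable positive times, which is part of the definition of Leray--Hopf solution in \cite{CH}. We do not decide whether that stronger inequality implies \eqref{linf}, nor whether classical solutions of \eqref{sqg} blow up.

\subsection{Structure of the paper}
Section \ref{s:pre} collects preliminaries and Section \ref{s:prop} formulates the inductive property. We study thin layers in Section \ref{s:layer} and realize a family of rings in Section \ref{s:ring}. The induction is closed in Section \ref{s:ind}, and the theorems are proved in Section \ref{s:end}.

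\section{Preliminaries}\label{s:pre}
\subsection{Notation}
Let $\alpha<\frac12$, $\sigma:=1-2\alpha$, $p:=\sigma/10$, $\Lambda:=(-\Delta)^{1/2}$ and $u[f]:=\nabla^\perp\Lambda^{-1}f$. We set
\[
B(f):=u[f]\cdot\nabla f,\qquad\B(f,g):=u[f]\cdot\nabla g+u[g]\cdot\nabla f,
\]
so that $B(g+f)-B(g)=\B(f,g+f/2)$. We study
\begin{equation}\label{eq}
\partial_t\theta+B(\theta)+\nu\La\theta=0 .
\end{equation}
To work \emph{at amplitude $a$ and scale $r$} means to replace $\theta$ by $a^{-1}\theta(rx,rt/a)$. This changes $\nu$ into $\nu r^\sigma/a$, which is at most $\nu$ if $r\le1\le a$.

Let $P$ be a smooth Fourier cut-off supported in $|\xi|\le1$ and equal to $1$ on $|\xi|\le\frac12$. Let $P'$ be its analogue at half the frequency. A function is \emph{band-limited} if its spectrum lies in $|\xi|\le1$, and \emph{high-pass} if it lies in $|\xi|\ge\frac12$.

A \emph{weight} is a positive function with $\omega(x)\le(1+|x-y|)^M\omega(y)$. We write
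\[
\|f\|_{s,\omega}:=\sup_x\|f\|_{C^s(B_1(x))}/\omega(x).
\]
Convolution with a Schwartz function is bounded in this norm, and so is $u[\cdot]$ on high-pass functions.

We use freely the classical H\"older estimates for $\partial_tf+v\cdot\nabla f+\nu\La f=F$ with $\nu\le1$. For high-pass $f$ they also hold in $\|\cdot\|_{s,\omega}$. Indeed, the part of the kernel of $\La$ in the unit ball obeys the maximum principle, and has a bounded commutator with a smoothed weight since $2\alpha<1$. The rest acts on $f$ as a constant plus a Schwartz kernel.

\subsection{Parameters}
Given a small $\eps$, we set
\[
K=\eps^{-\kappa},\quad k_0=K^c,\quad L=\eps^{-\kappa'},\quad\tau_0=K^{-3/2},\quad C_1=K^{1/3},\quad\V_0=\eps^{-2},\quad\nu_0=\eps^N .
\]
The parameters are chosen in the following order:
\begin{enumerate}
\item $c$ and $\kappa$ small;
\item $N$ large, then a number of iterations $N'\gg N/(c\kappa)$, then $s\gg N'$;
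\item $\kappa'$ small;
\item $M$ and a regularity index $l$, both large;
\item the geometric constants of Section \ref{s:ind}, and finally $\eps$.
\end{enumerate}
We write $X\lesssim Y$ if $X\le C'L^CY$. Here $C$ depends only on the parameters in (1) and (2), and $C'$ does not depend on $\eps$ or on the induction index. Thus $\lesssim$ absorbs $\log(1/\eps)$ and is beaten by any fixed power of $K$.

Exponents $C$ attached to $K$, to $1/\eps$, or to an amplitude $k\ge k_0$ are absolute constants. A quantity is \emph{negligible} if it is $O(\eps^{N-C})$. The symbol $o(1)$ refers to $\eps\to0$.

\subsection{Stresses}
A \emph{stress} is a field $R$ of symmetric matrices, and
\[
DR:=\operatorname{curl}\operatorname{div}R=(\partial_1^2-\partial_2^2)R_{12}+\partial_1\partial_2(R_{22}-R_{11}).
\]
The \emph{envelope} of $R$ is the weight
\[
\e_R(x):=\sup_y\,(1+|x-y|)^{-M}\|R\|_{C^{s+2}(B_1(y))}.
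\]
Since $Mp>2$, the integral $\int\e_R^p$ is comparable to the sum over unit squares $Q$ of $\|R\|^p_{C^{s+2}(Q)}$.

\begin{lemma}\label{l:stress}
\begin{itemize}
\item[(a)] A balanced $f$ supported in a unit square equals $DR$, with $R$ supported in the doubled square and $\|R\|_{C^{j+2}}\le C\|f\|_{C^j}$ for non-integer $j>0$. A balanced Schwartz function equals $DR$ with $R$ Schwartz, depending continuously on $f$.
\item[(b)] $D$ has a right inverse $D^{-1}$ with $\|D^{-1}f\|_{s+2,\omega}\le C\|f\|_{s,\omega}$ for high-pass $f$.
\item[(c)] If $\vartheta$ is high-pass and $g\in L^2$, then $P\B(\vartheta,g)=DS$ with $S$ band-limited and
\[
|S|\le C\|\vartheta\|_{s,\omega}(\|g\|_\infty+\|u[g]\|_\infty)\,\omega .
\]
\end{itemize}
\end{lemma}
\begin{proof}
The polynomials $\xi_1^2-\xi_2^2$ and $\xi_1\xi_2$ vanish together only at the origin. So $D$ has a right inverse with a smooth symbol homogeneous of degree $-2$. This gives (b) and, after truncating the kernel, reduces (a) to smooth $f$.

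By repeated integration, a smooth balanced $f$ equals $\sum c_{ij}\partial_i\partial_j\chi+\sum_{|\beta|=3}\partial^\beta f_\beta$, with $\chi$ a fixed bump and $(c_{ij})$ trace-free. The two polynomials above generate all cubic monomials, and (a) follows.

With $G_0(x)=1/(2\pi|x|)$ we have
\begin{equation}\label{H}
\int\B(f,g)\,F=-\iint f(x)g(y)H_F(x,y),\qquad H_F:=\nabla^\perp G_0(x-y)\cdot(\nabla F(x)-\nabla F(y)).
\end{equation}
This vanishes for $F=1,x_1,x_2,|x|^2$. Write $\vartheta=\sum_Q\vartheta_Q$, where $\vartheta_Q=(1-P')(\chi_Q\vartheta)$ and $\chi_Q$ is a partition of unity. Each $P\B(\vartheta_Q,g)$ is a balanced Schwartz function, and we sum the resulting stresses. The same argument with a slightly wider cut-off, followed by $P$, makes $S$ band-limited.
\end{proof}

\subsection{Forced solutions}
For a stress $S(t)$, piecewise continuous in time, $\Phi^S(\Theta)$ denotes the solution of
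\[
\theta(t)=\Theta+DS(t)-\int_0^t\big(B(\theta)+\nu\La\theta\big)\,dt' .
\]
Suppose that $S$ is band-limited and square integrable in space, $|S|\le C_1$, $\|\Theta\|_\X\le1$ and $t\le\tau_0$. The usual local theory, applied to $\Phi^S-DS$, gives
\begin{equation}\label{loc}
\|\Phi^S(\Theta)-DS\|_\X\le C_0,\qquad\|\Phi^S(\Theta)-DS-\Theta\|_{C^{s+1}}\le C\tau_0C_1^2=CK^{-5/6},
\end{equation}
where $C_0$ depends only on $s$. The low frequencies of the velocity cause no difficulty, since $B$ is a divergence.

\section{The control property}\label{s:prop}
A \emph{path} is a function which solves \eqref{eq} classically on finitely many consecutive time intervals, and which jumps at their endpoints by functions $DR^{(j)}$. The constants $A$ (large) and $\beta$ (small) below depend on $\eps$, but not on $J$.

\begin{definition}
Property $(\mathcal P_J)$ is the following statement. Let $0<\nu\le\nu_0$ and $\|\Theta\|_\X\le1$. Let $R$ be a stress with
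\[
\gamma:=\sup\e_R\le1,\qquad\V:=\int\e_R^p<\infty .
\]
Then there are a time $\tau\le\tau_0\gamma^{1/3}$, a band-limited stress $S(t)$ with $|S|\le C_1\e_R$ and $S(\tau)=0$, and a path $\theta$ from $\Theta+DR$ to $\Phi^S(\Theta)(\tau)$, such that $v=\theta-\Phi^S(\Theta)$ satisfies
\begin{align}
\int_0^\tau\|v\|_{\dot H^\alpha}^2\,dt+2^J\sum_j\|R^{(j)}\|_{L^1}&\le A\V,\label{cost}\\
\sup_t\Big(\|v\|_{H^\beta}^2+\int v^2\,\e_R^{-\beta}\Big)&\le A(\V+\V_0\gamma^{1/3}).\label{height}
\end{align}
\end{definition}

\begin{prop}\label{p:ind}
For $\eps$ small enough, $(\mathcal P_J)$ holds for every $J\ge0$.
\end{prop}

Property $(\mathcal P_0)$ holds with $\tau=0$ and a single jump. From now until the end of Section \ref{s:ind} we assume $(\mathcal P_{J-1})$.

A \emph{move} is an application of $(\mathcal P_{J-1})$ at an amplitude $a\ge1$ and a scale $r\in[\eps,1]$. We call $\Theta$ its \emph{background}, $R$ its \emph{target} and $S$ its \emph{leak}. Let $\gamma'$ and $\V'$ refer to the rescaled target $(ar^2)^{-1}R(r\,\cdot)$. We attach to the move the numbers
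\begin{equation}\label{move}
\text{duration}\le\tau_0\gamma'^{1/3}\,\frac ra,\qquad\text{price}:=ar^{2+\sigma}\V',\qquad\text{load}:=a^2r^2(\V'+\V_0\gamma'^{1/3}).
\end{equation}
We have no control on the leak beyond its bound. When we concatenate moves and intervals of free evolution, the \emph{visible solution} $\tilde\theta$ is obtained by replacing the path of each move by its $\Phi^S(\Theta)$.

\begin{lemma}\label{l:book}
Let $\Theta$ and $R$ be as in $(\mathcal P_J)$. Suppose that such a concatenation leads from $\Theta+DR$ to $\Phi^S(\Theta)(\tau)$, with $\tau$ and $S$ as required in $(\mathcal P_J)$. Suppose that
\begin{itemize}
\item the prices add up to at most $\V/8$;
\item each load is at most $(\V+\V_0\gamma^{1/3})/8$;
\item $\tilde\theta-\Phi^S(\Theta)$, its gradient and the rescaled envelopes of all targets are at most $\eps^{-C}\e_R$.
\end{itemize}
Then \eqref{cost} and \eqref{height} hold.
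\end{lemma}
\begin{proof}
The dissipation scales like $ar^{2+\sigma}$ and $\|R^{(j)}\|_{L^1}$ like $ar^4$. For $\beta$ small, the left side of \eqref{height} scales like $a^2r^2$ up to a factor $2$. The moves occupy disjoint time intervals, and the visible solution contributes at most $\eps^{-C}\V$. So the left side of \eqref{cost} is at most $2\eps^{-C}\V+A\V/4$. That of \eqref{height} is at most $2\eps^{-C}\V+A(\V+\V_0\gamma^{1/3})/2$. We take $A=4\eps^{-C}$.
\end{proof}

The next lemma turns a localized force into a band-limited one.

\begin{lemma}[Coarsening]\label{l:coarse}
Let $\|\Theta\|_\X\le C_0$, $\tau\le\tau_0$ and $\omega\le1$. Let $\hat\theta=\Phi^{\hat S}(\Theta)$, where $|\hat S|\lesssim C_1\omega$ and $\|D\hat S\|_{s+1,\omega}\lesssim C_1$. Then there are a band-limited $S$ with $S(\tau)=0$ and a stress $E$ such that
\[
\hat\theta(\tau)=\Phi^S(\Theta)(\tau)+D(\hat S(\tau)+E),\qquad\e_E\lesssim K^{-5/6}\omega .
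\]
For $t<\tau$ we have $|S-P\hat S|\lesssim K^{-5/6}\omega$ and $\|\hat\theta-\Phi^S(\Theta)\|_{s,\omega}\lesssim C_1$.
\end{lemma}
\begin{proof}
Let $\vartheta$ be the high-pass solution of
\[
\vartheta=(1-P)D\hat S-\int_0^t\big((1-P)\mathcal N+\nu\La\vartheta\big),\qquad\mathcal N:=\B(\vartheta,\hat\theta-\vartheta/2).
\]
Then $\hat\theta-\vartheta=\Phi^{S_0}(\Theta)$, where $DS_0=PD\hat S-\int_0^tP\mathcal N$. The function $\vartheta'=\vartheta-(1-P)D\hat S$ solves
\[
(\partial_t+u[\hat\theta]\cdot\nabla+\nu\La)\vartheta'=P\mathcal N-(u[\hat\theta]\cdot\nabla+\nu\La)(1-P)D\hat S-u[\vartheta]\cdot\nabla\Phi^{S_0}.
\]
We use Lemma \ref{l:stress}(c), the local theory behind \eqref{loc}, and a continuity argument. They give $\|\vartheta'\|_{s,\omega}\lesssim\tau_0C_1^2$ and $|S_0-P\hat S|\lesssim\tau_0C_1^2\,\omega$. Take $S=S_0$ for $t<\tau$, $S(\tau)=0$ and $E=(S_0-P\hat S+D^{-1}\vartheta')(\tau)$.
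\end{proof}

\section{Thin layers}\label{s:layer}
\subsection{Geometry}
Fix $n$ points $x_i$ in a translate of $\mathbb Z^2$, and constants $0<d\ll I_0\le\frac1{64}$ which do not depend on $\eps$. No constant below depends on $n$. Put $\omega:=\max_i(1+|x-x_i|)^{-M}$.

Around $x_i$ we use the angle $\varphi$ and $I=|x-x_i|^2/2$, so that $dx=dI\,d\varphi$. The $i$-th \emph{moat} is the annulus $|I-I_0|\le d$. Let $\chi_i$ equal $1$ on $|I-I_0|\le d/8$ and be supported in $|I-I_0|\le d/4$.

Suppose that each $\rho_i$ has zero mass and is supported where $|I-I_0|\le d/16$, and that $O$ vanishes near the supports of the $\chi_i$. The inviscid equation for $O+\sum\rho_i$ is then
\begin{equation}\label{sys}
\partial_tO+(u[O]+b)\cdot\nabla O=0,\qquad\partial_t\rho_i+(u[\rho_i]+U_i)\cdot\nabla\rho_i=0,
\end{equation}
where
\[
b:=\sum_i\nabla^\perp\big((1-\chi_i)\Lambda^{-1}\rho_i\big),\qquad U_i:=u[(1-\chi_i)O]+\sum_{j\ne i}u[\rho_j].
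\]
The fields $b$ and $U_i$ (the latter near $\rho_i$) are given by smooth kernels. The sums converge because the masses vanish. We use \eqref{sys} for general $O$ as well.

Let $h(\varphi)$ be close to $I_0$, and let $g(\varphi)\,d\varphi$ be the arclength on the curve $I=h(\varphi)$. A \emph{layer} of width $w$ over $h$ is a function
\[
\rho=w^{-1}\varrho(\varphi,Y),\qquad Y:=(I-h(\varphi))/w,
\]
with zero mass and with $\varrho$ supported in a fixed strip $|Y|\le C'$. Its \emph{size} is $\|\varrho\|_{C^l}$. We set
\[
m:=\int\varrho\,dY,\qquad\p:=\int Y\varrho\,dY,\qquad\bar\p:=\oint\p\,g^{-1}d\varphi,
\]
and call $m$ the \emph{density} of the layer. A \emph{layer stress} is a stress $w\,\mathsf R(\varphi,Y)$ supported in such a strip, and its size is $\|\mathsf R\|_{C^l}$.

\begin{lemma}\label{l:pot}
On the strip we have
\[
\Lambda^{-1}\rho=-\frac1{\pi g}\int\log|Y-Y'|\,\varrho(\varphi,Y')\,dY'+\psi_0(\varphi)+w\,\psi_1(\varphi,Y).
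\]
The functions $\psi_0,\psi_1$ are linear in $\varrho$, and are smooth tame maps of $(h,\varrho)$ with constants $O(\log\frac1w)$.
\end{lemma}
\begin{proof}
Let $x$ and $x'$ lie on the curves $I-h=\mathsf n$ and $I-h=\mathsf n'$. For $x'$ near $x$, the Morse lemma with parameters gives $|x-x'|^2=\mathsf y^2+(\mathsf n-\mathsf n')^2\mathsf g^2$. Here $\mathsf y$ is a smooth parameter on the second curve, and $\mathsf g$ is smooth and equals $1/g$ when $\mathsf n=\mathsf n'=0$. Hence
\[
\oint\frac{f(\varphi')}{|x-x'|}\,d\varphi'=a_1\log|\mathsf n-\mathsf n'|+a_2,
\]
where $a_1,a_2$ are smooth in $(\varphi,\mathsf n,\mathsf n')$ and $a_1(\varphi,0,0)=-2f(\varphi)/g$. Take $f=\varrho(\cdot,Y')$, $\mathsf n=wY$ and $\mathsf n'=wY'$. Expand $a_1,a_2$ to first order in $w$ and integrate in $Y'$. The logarithmic integrals are smooth in $Y$ because $\varrho$ is smooth and compactly supported.
\end{proof}

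In the variables $(\varphi,Y)$, with $h$ fixed, the second equation of \eqref{sys} reads
\begin{equation}\label{lay}
\partial_t\varrho+w^{-1}(\psi_Y\varrho_\varphi-\psi_\varphi\varrho_Y)=0,
\end{equation}
where $\psi$ is the stream function of $u[\rho_i]+U_i$. So a layer of size $\mu$ changes little in times much shorter than $w/\mu$. This is far longer than its turnover time $w^2/\mu$.

\subsection{Loss of derivatives}\label{s:loss}
The maps used below are built from products, derivatives, changes of variables, Lemma \ref{l:pot} and one fixed linear inverse. They are smooth and tame in the sense of \cite{Ham}, and they lose a number of derivatives that does not depend on $l$. We adopt two conventions.

\emph{Regularization.} Graphs $h$ and prescribed densities $m$ are measured in $H^l$. Before each use we truncate their Fourier series at frequency $L$, which does not increase this norm. Layers that arise as errors are cut off at distance $O(1/L)$ from the edge of the strip, where they vanish to order $l$. They are then mollified at scale $1/L$ with a kernel having $l$ vanishing moments.

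For $l$ large these changes are negligible in $C^{l/2}$. Afterwards $j$ further derivatives cost only $L^j\lesssim1$. We can therefore state all estimates at the fixed regularity $l$.

\emph{Picard iteration.} Suppose that a tame fixed point map gains a factor $K^{-c/8}$ at each application, with loss of derivatives. Then its $N'$-th iterate is a fixed point up to a negligible error; we call it an \emph{approximate solution}. Iterating the same estimate $N'$ times shows that two approximate solutions differ by $\lesssim$ the difference of their inputs, plus a negligible term. This applies to \eqref{lay} on time intervals of length $K^{-1/2}w/\mu$ when $|U_i|\lesssim K^{1/3}$. The iterates do not enlarge supports, and $U_i$ need only be measurable in time.

\subsection{Two lemmas on stresses}
Fix an even $\chi_0\in C_c^\infty(\R)$, positive exactly on $(-1,1)$, with $\int\chi_0=1$.

\begin{lemma}\label{l:ls}
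A layer $\rho$ equals $DR+\rho'$, where $R$ is a layer stress of size $\lesssim\|\varrho\|+\|\p\|/w$, and $\rho'$ is a layer of size $\lesssim\|m\|+|\bar\p|+w\|\varrho\|$.
\end{lemma}
\begin{proof}
Write $\varrho=m\chi_0-\p\chi_0'+\partial_Y^2F$ with $F$ supported in the strip. For a suitable matrix $\mathsf T(\varphi)$ we have $D(wF\mathsf T)=w^{-1}(\partial_Y^2F+O(w\|F\|))$.

Next let $X=\nabla^\perp(I-h)$. This field is divergence-free, acts as $\partial_\varphi$ at fixed $Y$, and has length $g+O(w)$. Thus
\[
D\big(\mathsf z(\varphi)\chi_0(Y)X\otimes X\big)=w^{-1}\big(g\,\partial_\varphi(g\mathsf z)\,\chi_0'+O(w\|\mathsf z\|)\big).
\]
We solve $g\,\partial_\varphi(g\mathsf z)=-\p+\text{const}$ with a constant of size $|\bar\p|$.
\end{proof}

\begin{lemma}\label{l:int}
Dilate one curve by $1/w$, and let $S$ and $f$ be supported within distance $O(L)$ of it. Suppose that their derivatives are bounded by $1$, and that $U$ is divergence-free with $|\nabla^jU|\le w^j$ for $j\geq0$. Then
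\[
\B(DS,f)+U\cdot\nabla DS=DS'+\mathsf c .
\]
Here $S'$ is supported within distance $O(L)$ of the curve and has derivatives $\lesssim1$. The function $\mathsf c$ is a combination of $\chi_0(Y)\cos\varphi$, $\chi_0(Y)\sin\varphi$ and $\chi_0'(Y)$, with coefficients $\lesssim w^2$. The construction is linear in $S$ and in $(f,U)$, and loses a bounded number of derivatives.
\end{lemma}
\begin{proof}
Use a partition of unity in $\varphi$ to cut the tube into $O(1/w)$ cells, indexed by $j$. Suppose that a sum of functions supported in consecutive cells is balanced. Pass the four moments of each partial sum to the next cell by a fixed bump, and apply Lemma \ref{l:stress}(a) in each cell. This gives a stress bounded, in each cell, by the local term and by the moments of the partial sum about that cell.

Each $\B(DS_j,f_{j'})$ is balanced by \eqref{H}. If the two cells are at distance $\ell\gg L$, its part in cell $j$ is $\lesssim\ell^{-2}$. Its part in cell $j'$ is $\lesssim\ell^{-4}$ and has zero mass. Along the shorter arc between them the stress is therefore $\lesssim\ell^{-3}$. Both $\sum\ell^{-2}$ and $\sum\ell\cdot\ell^{-3}$ converge.

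Each $U\cdot\nabla DS_j$ has zero mass and first moments $\lesssim w^2$. Its $|x|^2$-moment about its own cell is $\lesssim w$. So all partial sums have moments $\lesssim1$. We remove the total moments by $\mathsf c$, with coefficients $\lesssim w^3,w^3,w^2$ respectively. The partial sums of $\mathsf c$ also have moments $\lesssim1$.
\end{proof}

\subsection{Prepared rings}
Appendix \ref{a:prof} provides an even $\Gamma\in C_c^\infty(\R)$ with $\int\Gamma=0$ and the following properties. The set $\mathcal Y:=\operatorname{supp}\Gamma'$ consists of four intervals. Let $\mathbb P$ be the orthogonal projection in $L^2(\mathcal Y)$ onto $\mathcal W:=\{1,\Gamma'\}^\perp$, and let
\[
\mathcal L\eta(y):=-\frac1\pi\int\Gamma'(y')\log|y-y'|\,(\eta(y)-\eta(y'))\,dy' .
\]
Then $\eta\mapsto(\mathbb P\mathcal L\eta,\int\Gamma'\eta)$ is a tame isomorphism from smooth functions of mean zero on $\mathcal Y$ onto $(\mathcal W\cap C^\infty)\times\R$. There is also an even $e\in\mathcal W$ with $\int y\Gamma'e\ne0$.

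By \emph{data} we mean $\dd=(k,(h_i,m_i,q_i)_i,O)$, where $k_0\le k\le K$, $q_i\in\R$, $\oint m_i=0$ and
\[
\|h_i-I_0\|+\|m_i\|/k+|q_i|\lesssim k^{-1/4},\qquad\|O\|_{\X}\lesssim1 .
\]
Outer fields $O$ and their velocities are compared in $C^{s/2}$.

\begin{prop}\label{p:prep}
For all data $\dd$ there is an approximate solution of \eqref{sys} on $[0,k^{-3/2}]$, the \emph{reference solution}. Up to a negligible error, $\rho_i(t)$ is a layer $\Pi_i(\dd(t))$ of width $\eps$ over $h_i(t)$, with density $m_i(t)$ and size $\lesssim k$. Here $\dd(0)=\dd$, while $k$ and $q_i$ are constant in time. Moreover:
\begin{itemize}
\item[(i)] $\partial_th_i$, $\partial_tm_i$ and $\partial_tO$ are bounded by $k^C$, and are $k^C$-Lipschitz in the data.
\item[(ii)] $\Pi_i(\dd)=\Pi^0(k,h_i,m_i,q_i)+\eps\,\Pi^1_i(\dd)$, with bounds and Lipschitz constants $k^C$.
\item[(iii)] The moment $\p$ of $\Pi^0$ equals $q_i$ times a map with bound and Lipschitz constant $k^C$. Also $\partial_{q_i}\bar\p=c_*k(1+o(1))$ with $c_*\ne0$.
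\end{itemize}
\end{prop}
\begin{proof}
\textit{Step 1: Equations for the level curves.}
We drop the index $i$. We look for $\varrho$ with $\varrho(\varphi,g\zeta(\varphi,y))=k\Gamma(y)$ for $y\in\mathcal Y$, and locally constant elsewhere. Here $\zeta=y+\eta$, and $\eta$ has mean zero on $\mathcal Y$.

A level curve $I=Z(\varphi)$ moves by $\partial_tZ=-\partial_\varphi[\psi(\varphi,Z)]$. We absorb the stream function of $U_i$ in $\psi_0,\psi_1$. By Lemma \ref{l:pot},
\begin{equation}\label{cont}
\partial_t(h+\eps g\zeta)=-\partial_\varphi\big[k\Psi(\zeta)+\psi_0+\eps\psi_1\big],
\end{equation}
where
\[
\Psi(\zeta)(y):=-\frac1\pi\int\Gamma'(y')\,\ell(\zeta(y)-\zeta(y'))\,dy',\qquad\ell(z):=z\log|z|-z .
\]
Since $\ell$ is odd, $\int\Gamma'\Psi(\zeta)=0$. Also $\Psi(y+\eta)=\Psi(y)+\mathcal L\eta+O(\eta^2)$.

We take the mean of \eqref{cont} over $\mathcal Y$, its product with $\Gamma'$, and its projection by $\mathbb P$. With $g_0=\sqrt{2I_0}$, we obtain the first three of the equations
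\begin{align}
\partial_th&=-\partial_\varphi\operatorname{mean}_{\mathcal Y}\big[k\Psi(\zeta)+\psi_0+\eps\psi_1\big],\label{a}\\
\partial_tm&=k\,\partial_\varphi\!\int\Gamma'\psi_1,\qquad\text{where }m=-kg\!\int\Gamma'\eta,\label{b}\\
\partial_\varphi\mathbb P\Psi(\zeta)&=-\tfrac\eps k\,\mathbb P\big[\partial_t(g\zeta)+\partial_\varphi\psi_1\big],\label{c}\\
\oint g\,\mathbb P\zeta\,d\varphi&=2\pi g_0\,(y+qe).\label{d}
\end{align}
We impose \eqref{d}, which implies the angular mean of \eqref{c}.

\textit{Step 2: The iteration.}
Use the time variable $k^{3/2}t$. Given $(h,m,O,\eta)$, first update $h$, $m$ and $O$ by integrating \eqref{a}, \eqref{b} and \eqref{sys} in time. For the unknowns $(h,m/k,O)$ this step has Lipschitz constant $\lesssim k^{-1/2}$. In the far fields we subtract a fixed bump to keep the masses equal to zero.

Then update $\eta$. The function $\int\Gamma'\eta$ is given by $m$. The non-zero angular modes of $\mathbb P\mathcal L\eta$ are given by \eqref{c}, and the zero mode of $\mathbb P\eta$ by \eqref{d}. Here we move to the right, and evaluate at the old $\eta$, the quadratic part of $\Psi$, the term $(g-g_0)\eta$ and the terms containing $\eps$. By the choice of $\Gamma$, these relations determine $\eta$.

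This second step has Lipschitz constant $\lesssim1$ in $(h,m/k)$ and $\lesssim k^{-1/4}$ in $\eta$. Hence every two iterations gain a factor $\lesssim k^{-1/4}$, and Section \ref{s:loss} provides an approximate solution.

\textit{Step 3: Properties.}
Let $\Pi(\dd)$ be the value of the approximate solution at $t=0$. Its time translates are approximate solutions with data $\dd(t)$. So its value at time $t$ is $\Pi(\dd(t))$, up to a negligible error.

The iterate is a smooth tame function of the data and of the coefficient $\eps$ in \eqref{c}. This gives (i). If that coefficient is replaced by zero, then $\eta(0)$ depends only on $(k,h,m,q)$. This defines $\Pi^0$ and gives (ii).

If in addition $q=0$, every iterate $\eta(0)$ is odd in $y$. Then $\p=-\frac k2g^2\int\Gamma'\zeta^2$ vanishes. To leading order $\partial_q\eta=e$, which gives (iii).
\end{proof}

\begin{lemma}[Deposit]\label{l:dep}
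There is a constant $c_1\ne0$ with the following property. Let $T=K^{-7/4}$, $k=K$ and $|a_i|\le1$. Suppose that, up to errors $\eps K^C$,
\[
h_i=I_0+c_1K^{-1/4}a_i\sin(2\varphi-\varphi_i),\qquad m_i=0,\qquad q_i=0,
\]
in $H^{20l}$. Then $\|m_i(T)-a_i\cos(2\varphi-\varphi_i)\|_{H^l}\le K^{-1/5}$.
\end{lemma}
\begin{proof}
On $[0,T]$, \eqref{a} and \eqref{b} show that $h$ and $m/K$ change by $\lesssim K^{-3/4}$. Since $\oint(g-g_0)\lesssim K^{-1/2}$, we get $\eta\lesssim K^{-1/2}$. Thus $\rho$ differs from $\rho^0:=K\eps^{-1}\Gamma(\mathsf n/\eps)$ by a layer of size $\lesssim K^{1/2}$, where $\mathsf n$ is now the signed distance to the curve.

Let $F$ be a test function depending only on $\varphi$ in the moat. By \eqref{H}, up to a negligible error,
\[
\frac d{dt}\oint mF\,d\varphi=\frac12\iint\rho\rho\,H_F+\int\rho\,U\cdot\nabla F .
\]
The last term is $\lesssim K^{5/4}$. Since $|H_F|\le C/|x-y|$, replacing $\rho$ by $\rho^0$ costs $\lesssim K^{3/2}$.

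Let $\mathbf t$ and $\mathbf n$ be the tangent and the normal to the curve. Integrate $H_F(x,\cdot)$ over the curve at distance $\mathsf n'$. On the arc of length $\sqrt\eps$ nearest to $x$, replace $H_F$ by its homogeneous part and the curve by its tangent. On the rest, replace $\mathsf n$ and $\mathsf n'$ by zero. The result is
\[
\pm\tfrac1\pi\,\nabla^2F(\mathbf t,\mathbf n)\log|\mathsf n-\mathsf n'|+(\text{a term independent of }\mathsf n,\mathsf n')+O(\eps^{1/3}).
\]
The middle term drops out because $\int\Gamma=0$. For the same reason $\iint\log|y-y'|\,\Gamma(y)\Gamma(y')$ is strictly negative.

By Frenet's formulas, the arclength integral of $\nabla^2F(\mathbf t,\mathbf n)$ equals $\pm\oint F\,\partial_\varphi\varkappa\,d\varphi$, where $\varkappa$ is the curvature. Hence, for some $c_2\ne0$,
\[
\partial_tm=c_2K^2\partial_\varphi\varkappa+O(L^CK^{3/2})\quad\text{in }H^{-5}.
\]
Now $\partial_\varphi\varkappa=6g_0^{-3}c_1K^{-1/4}a_i\cos(2\varphi-\varphi_i)+O(L^CK^{-1/2})$. We choose $6g_0^{-3}c_1c_2=1$. The error at time $T$ is $\lesssim K^{-1/4}$ in $H^{-5}$, and $\lesssim K^{1/4}$ in $H^{20l}$. Interpolation concludes the proof.
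\end{proof}

\section{Realization of a family of rings}\label{s:ring}
Let $\phi$ be a mollifier supported in the unit disc whose moments of orders $1$ to $s+3$ vanish, and let $\phi_w=w^{-2}\phi(\cdot/w)$. Let $G_{I_0}(x):=(I_0-|x|^2/2)_+$. For a constant symmetric matrix $\mathsf A$,
\begin{equation}\label{atom}
D(\mathsf AG_{I_0})=\big[\mathsf A_{12}(x_1^2-x_2^2)+(\mathsf A_{22}-\mathsf A_{11})x_1x_2\big]\,\delta(I-I_0).
\end{equation}
This is a line density of the form $a\cos(2\varphi-\varphi_0)$. We let $w_*$ be a dyadic fraction of $d$ comparable to a large negative power of $L$, so that $1/w_*\lesssim1$.

\begin{prop}\label{p:round}
Let $\|\theta_0\|_\X\lesssim1$, and assume that $\|\theta_0\|_{C^{s+1}}\lesssim K^{-1/2}$ in the moats. Let $|\mathsf A_i|\le1$ and $R^{\rm dep}:=\phi_{w_*}*\sum_i\mathsf A_iG_{I_0}(\cdot-x_i)$. Then a concatenation of moves and free evolutions leads from $\theta_0$ to
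\[
\Phi^{\hat S}(\theta_0)(\tau)-D\hat S(\tau)+D(R^{\rm dep}+E),
\]
where
\[
\tau=o(\tau_0),\qquad|\hat S|\le o(C_1)\,\omega,\qquad\|D\hat S\|_{s+1,\omega}\lesssim C_1,\qquad\e_E\lesssim K^{-1/6}\omega .
\]
The total price is $o(n)$ and all loads are $o(n+\V_0)$. The function $\tilde\theta-\Phi^{\hat S}(\theta_0)$, its gradient and the rescaled envelopes of the targets are at most $\eps^{-C}\omega$.
\end{prop}

\subsection{Negligible errors are harmless}
We design the process for the inviscid system, allowing negligible errors. A \emph{model} consists of an exact solution $O^\circ$ of the first equation of \eqref{sys}, vanishing near the supports of the $\chi_i$, and of functions
\begin{equation}\label{model}
\rho_i(t)=DS_i^\circ(t)+\mathsf r_i(t)-\int_0^t(u[\rho_i]+U_i)\cdot\nabla\rho_i .
\end{equation}
The errors $\mathsf r_i$ have zero mass, are supported near the rings, and are negligible in $C^{s+2}$ at the current scale. We write $\rho=\sum\rho_i$.

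The model starts with $\rho=0$. It is built in at most $\eps^{-C}$ steps, of total duration at most $\tau_0$. Each step has a scale $w$ and an amplitude $a\le\eps^{-C}$ at which $O^\circ+\rho$ has $\X$-norm at most $\frac12$ at the start, after any jump. There are two kinds of steps.
\begin{itemize}
\item A \emph{free step} lasts at most $K^{-1}w/a$, and $S_i^\circ$ is constant during it.
\item In a \emph{kick} with target $R$, $\rho$ jumps by $-DR$. It is then forced by the leak of the corresponding move, cut off at distance $Lw$ from $\operatorname{supp}R$.
\end{itemize}
Before each step the model evolves freely for the very short duration of a \emph{reset}, defined in the next proof. In all our models, $\|O^\circ\|_\X\lesssim1$, the local $L^1$ norms of $\rho$ and $u[\rho]$ are $\lesssim K$, and $b,U_i\lesssim K^{1/3}$.

\begin{lemma}[Tracking]\label{l:track}
Every model is realized by moves starting from $O^\circ(0)$, with visible solution $\tilde\theta=O+\rho+z$. Here $O-O^\circ$ is negligible in $C^{s+1}$, $\|O\|_\X\lesssim1$, and $z$ is high-pass and negligible in $\|\cdot\|_{s,\omega}$ at the current scale. The resets add $o(n)$ to the price and have loads $o(n+\V_0)$.
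\end{lemma}
\begin{proof}
A reset is the move with background $O+\rho$ and target $D^{-1}z$. A kick is realized by the move with target $R+D^{-1}z$. Let $t_j$ be the starting times of the moves.

Let $W$ be $D$ applied to the parts of the leaks which the model does not see, minus $\sum\mathsf r_i$. With $o:=O-O^\circ$, define $O$ and $z$ by
\begin{align}
O&=O^\circ(0)+PW-\int_0^t\big[(u[O]+b)\cdot\nabla O+\nu\La O+P\mathcal M\big],\label{O}\\
z&=(1-P)W-\sum_{t_j\le t}z(t_j^-)-\int_0^t\big[(1-P)\mathcal M+\nu\La z\big],\notag\\
\mathcal M&:=u[o]\cdot\nabla\rho+(u[\rho]-b)\cdot\nabla o+\B(z,O+\rho+z/2)+\nu\La\rho .\notag
\end{align}
Adding these to \eqref{model} shows that $O+\rho+z$ is the visible solution. Since $O$ receives only smooth sources, it remains bounded in $\X$.

Let $\mathsf Y$ be the supremum in time of the $C^{s+1}$ norms of $o-PW$ and of its velocity. Let $\mathsf Z$ be the supremum of the weighted norm, at the current scale, of $z$ minus its contribution from $W$. Put $\mathsf w:=\eps^{N-C}+\eps^{-C}\int\|W\|\,dt$.

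The function $z$ is erased at each $t_j$. Between two such times the Lipschitz norm of the velocity has time integral at most $K^{-1/2}$. Also, $u[\cdot]$ costs only $\log\frac1w$ on high-pass functions at scale $w$. Hence $\mathsf Z\lesssim\mathsf Y+\mathsf w$.

The nonlinear terms of $\mathcal M$ are divergences, so $P\mathcal M$ is estimated by the local $L^1$ norms of $\rho$ and $u[\rho]$. Hence
\[
\mathsf Y\lesssim K\tau_0(\mathsf Y+\mathsf Z)+\mathsf w,\qquad\text{and so}\qquad\mathsf Y+\mathsf Z\lesssim\mathsf w .
\]

Let $\mathsf X=\mathsf Y+\mathsf Z+\eps^N$. A reset has $\gamma'\le\eps^{-C}\mathsf X$ and lasts at most $\eps^{-C}\mathsf X^{1/3}$. So it contributes at most $\eps^{-C}\mathsf X^{4/3}$ to $\int\|W\|$, and at its end $z\le\eps^{N-C}+\eps^{-C}\mathsf X^{4/3}$. The unseen leak of the following kick obeys the same bound, because $L^{-M}\le\eps^N$. Summing over the steps,
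\[
\mathsf X\le\eps^{N-C}+\eps^{-C}\mathsf X^{4/3}.
\]
For $N$ large a continuity argument shows that $\mathsf X$ is negligible. Each reset then has $\V'\le\eps^{p(N-C)-C}n$, and \eqref{move} gives the last claim.
\end{proof}

\subsection{Sweeps}
\begin{lemma}\label{l:sweep}
Let $\eps\le w\le w_*$, and let $\mu\le K^C$ exceed a large power of $L$. Suppose that the $\rho_i$ are layers of width $w$ and size at most $\mu/L^C$, and let $\lambda\le\mu/L^C$. Assume that
\begin{equation}\label{ts}
\ts:=\mu^{11}\tau_0(\lambda/\mu)^{1/3}+\eps\le K^{-1}.
\end{equation}
Then the model can be continued for a time at most $\ts w/\mu$, as follows. Ring $i$ is visited once, at a time $t_i$. At that time we may choose a layer stress $R_i$ of size at most $\lambda$, depending on the current state.

At the end the rings are layers. Outside their own visits, they and $O^\circ$ solve \eqref{sys} with jumps $-DR_i$ at $t_i$, up to an error of size $\lesssim K^{2/3}\ts w\lambda$ and a negligible one. The total price is at most $\mu^9w^\sigma n$ and the loads are $o(n+\V_0)$.
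\end{lemma}
\begin{proof}
We work at amplitude $\mu/w$ and scale $w$. Split the rings into $\lceil\mu^3/w\rceil$ groups whose cardinalities differ by at most one, and visit the groups in turn. Cut each $R_i$ into $\lceil\lambda\mu^6\rceil$ equal pieces, and apply each piece by one kick for the whole group.

During the visit we write $\rho_i$ as a layer plus $DS_i$. By Lemma \ref{l:int},
\[
\B(DS_i,\rho_i-DS_i/2)+U_i\cdot\nabla DS_i=DS_i'+\mathsf c_i .
\]
We let $S_i$ be the truncated leak minus $\int S_i'\,dt$. We let the layer solve \eqref{lay} with source $-\mathsf c_i$. Both equations are solved by Picard iteration.

In the rescaled variables the leak is $\lesssim C_1$ times the target, $S_i'\lesssim C_1S_i$, and a kick lasts at most $\tau_0$. At its end the leak vanishes, so $S_i$ is $\lesssim K^{-5/6}$ times the target. We make $S_i$ the target of another kick. After $N'$ repetitions $S_i$ is negligible, and we move it into $\mathsf r_i$. The layers see $S_i$, and see each other, only through smooth kernels and the coefficients of $\mathsf c_i$. So the loss of derivatives does not accumulate from one piece or group to the next.

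Each of these kicks has $\gamma'\lesssim\min\{\lambda/\mu,\mu^{-7}\}$ and $\V'\lesssim(nw/\mu^3+1)/w$. Its load is therefore
\[
\lesssim n/\mu+\mu^2/w+\mu^{-1/3}\V_0=o(n+\V_0).
\]
The bounds on the price and on the duration follow from \eqref{move}. A single visit lasts at most $\ts w^2/\mu$.

It remains to estimate the error. Spreading a jump over its visit causes an error $\lesssim K^{1/3}\ts w\lambda$. The $\mathsf c_i$ contribute $\lesssim K^{2/3}\ts w^2\lambda$. Since $\|S_i\|_{L^1}\lesssim C_1\lambda w^2$, the far fields of the $DS_i$ contribute $\lesssim C_1\ts w^2\lambda$.
\end{proof}

We say that the rings are \emph{$\delta$-prepared} with data $\dd$ if the outer field of $\dd$ is $O^\circ$ and each $\rho_i-\Pi_i(\dd)$ has size at most $\delta$.

\begin{lemma}[Change of amplitude]\label{l:amp}
Let the rings be $\delta$-prepared with amplitude $k$, where $\delta\le\eps K^C$ and $|q_i|\le q_*\le\eps K^C$. Let $0\le\Delta\le1$ and
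\[
\lambda:=k^C\big(\delta/\eps+\Delta(1+q_*/\eps)\big).
\]
Assume \eqref{ts} with $w=\eps$ and $\mu=\max\{k^2,L^C\lambda\}$, and assume $k^C\ts\le K^{-3/4}$. Then one sweep makes the rings $\delta'$-prepared with amplitude $k\pm\Delta$, where
\begin{equation}\label{rec}
\delta'\lesssim k^C\big(\eps\Delta+\eps\delta+\ts\delta\big)+K^{2/3}\ts\eps\lambda+\eps^{N-C}.
\end{equation}
The data $h_i,m_i$ change by $\lesssim k^C(\delta+\eps)$. The number $\bar\p$ of $\Pi_i$ changes by $\lesssim k^C(\delta+\delta'+\eps\Delta+\eps q_*+\eps^2)$.
\end{lemma}
\begin{proof}
Until its visit, ring $i$ is compared with the reference solution of the old data. At time $t_i$ we define new data $\dd^i$. We take the old data at time $t_i$, with outer field $O^\circ(t_i)$, and replace $k$ by $k\pm\Delta$. We also choose $m_i$ and $q_i$ so that $\Pi_i(\dd^i)$ has the same $m$ and $\bar\p$ as $\rho_i(t_i)$. This is possible by Proposition \ref{p:prep}(iii). From then on, ring $i$ is compared with the reference solution issued from $\dd^i$.

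Let $\delta^*$ be the largest size, during the sweep, of the difference between a ring and its current reference. By (ii) and (iii), the layer $\rho_i(t_i)-\Pi_i(\dd^i)$ has size $\lesssim k^C(\delta^*+\Delta)$. Its moment $\p$ is $\lesssim k^C(\delta^*+(q_*+\eps)\Delta)$, and its $m$ and $\bar\p$ are negligible. By Lemma \ref{l:ls} it equals $DR_i$ plus a layer of size $\lesssim\eps k^C(\delta^*+\Delta)$. We use this $R_i$ in Lemma \ref{l:sweep}.

The sweep lasts less than $\eps$. By (i), the graphs and densities of all the references differ by $\lesssim k^C(\delta^*+\eps\Delta)$. The far field of a layer is determined by its graph and density, up to $\eps$ times its size. So the fields $U_i$ of the model and of all the references differ by $\lesssim k^C(\delta^*+\eps\Delta)$.

We now apply the stability estimate of Section \ref{s:loss} to \eqref{lay}. Up to the error in Lemma \ref{l:sweep}, a ring differs from its reference by
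\[
\lesssim\delta+\ts k^C(\delta^*+\eps\Delta)\ \text{ before its visit,}\qquad\lesssim\eps k^C(\delta^*+\Delta)+\ts k^C(\delta^*+\eps\Delta)\ \text{ after it.}
\]
Absorbing $\delta^*$, we find that $R_i$ has size at most $\lambda$, and that the second quantity obeys \eqref{rec}.

At the end of the sweep, collect $(h_i,m_i,q_i)$ from the $i$-th reference and take $O^\circ$ as the outer field. By (ii), this changes $\Pi_i$ only by $\lesssim\eps k^C(\delta^*+\Delta)$. The last two assertions follow from (i), (iii) and the matching at $t_i$.
\end{proof}

\subsection{Proof of Proposition \ref{p:round}}
\textit{Step 1: We empty the moats.}
Cut the part of $\theta_0$ in a slightly smaller moat into pieces of diameter $d$. Balance each piece by a bump placed just outside the moat. By Lemma \ref{l:stress}(a), this gives a target $\lesssim K^{-1/2}$ whose background vanishes in the smaller moat.

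After the move, compare the solution with the pure transport of this background by the same velocity. In a still smaller moat, its $C^{s+1}$ norm has been multiplied by $\lesssim K^{-5/6}$, up to a term $\lesssim\nu$. We repeat this $N'$ times. The last target is negligible, and we treat that move as the first reset. Its background $O^\circ(0)$ vanishes on $|I-I_0|\le d/2$.

These moves have price and loads $o(n)+o(\V_0)$ as required, and their duration is $o(\tau_0)$. They contribute $\lesssim K^{-1/2}C_1\,\omega$ to $\hat S$, and $\lesssim K^{-1/2}\omega$ to its final value. From now on we build a model. Up to the end of Step 4 we use $20l$ in place of $l$.

\textit{Step 2: We create rings of amplitude $k_0$.}
Choose $h_i$ as in Lemma \ref{l:dep}, with $a_i$ and $\varphi_i$ given by \eqref{atom}. The layer $\Pi^0(k_0,h_i,0,0)$ has $\p=0$ and negligible $m$. By Lemma \ref{l:ls}, one sweep creates it up to an error $\eps k_0^C$.

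By (ii) and the comparison in the proof of Lemma \ref{l:amp}, the rings are then $\eps k_0^C$-prepared. We apply Lemma \ref{l:amp} $N'$ times with $\Delta=0$. Here $\mu\le k_0^C$. So for $c$ small \eqref{ts} holds, and $\delta'\le K^{-1/4}\delta+\eps^{N-C}$. Thus $\delta$ becomes negligible, and $|q_i|\le\eps k_0^C$.

\textit{Step 3: We raise the amplitude to $K$.}
Apply Lemma \ref{l:amp} repeatedly with $\Delta\le K^{-C_*}$, using at most $K^{C_*+2}$ sweeps. As long as $q_*\le\eps K^C$ and $\delta\le\eps K^{C-C_*}$, we have $\lambda\le K^{C-C_*}$. So $\ts$ is below any prescribed power of $1/K$ if $C_*$ is large. Then \eqref{rec} gives
\[
\delta'\le\tfrac12\delta+\eps K^C\Delta+\eps^{N-C}.
\]
The exponent of $K$ here does not depend on $C_*$ or on the exponent in the bound for $q_*$.

Since $\sum\Delta\le K$, the sum of all the $\delta$ is at most $\eps K^C$. The total change of $\bar\p$ is therefore at most $\eps K^C$, and (iii) recovers the bound on $q_*$. The data $h_i,m_i$ change in total by at most $\eps K^{C+C_*}$. After $N'$ further sweeps with $\Delta=0$, $\delta$ is negligible.

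\textit{Step 4: The rings evolve for the time $T$.}
We take the reference solution as the model, in free steps. Its outer field differs negligibly from the exact solution $O^\circ$. By Lemma \ref{l:dep}, the densities become $a_i\cos(2\varphi-\varphi_i)+O(K^{-1/5})$. In particular $m_i\lesssim1$. We then lower the amplitude back to $k_0$ as in Step 3.

Steps 2 to 4 last $T+\eps K^{C}$. Their price is at most $K^C\eps^\sigma n$, which is $o(n)$ for $\kappa$ small.

\textit{Step 5: We widen the rings.}
Let $e_0$ be the present ring. Choose widths $w_0,w_1,\dots$ which double at each step, with $\eps\le w_0<2\eps$ and last width $w_*$. Suppose that before the $j$-th sweep the ring equals
\[
\phi_{w_{j-1}}*(e_0+\dots+e_{j-1})+e_j .
\]
We prescribe the jump which turns this into $\phi_{w_j}*(e_0+\dots+e_j)$. We let $e_{j+1}$ be the error at the end of the sweep.

As in Lemma \ref{l:stress}(a), both $\phi_{w_j}-\phi_{w_{j-1}}$ and $\phi_{w_j}-\delta_0$ are $D$ of a bounded stress supported in $B_{2w_j}$. So the jump is given by a layer stress. Moreover $\phi_{w_j}*e_0$ has size $\lesssim1+k_0\eps/w_j$. Lemma \ref{l:sweep} therefore applies with $\mu_j=L^C(1+k_0\eps/w_j)$, and $e_{j+1}$ has size at most $K^{-1/4}$.

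The price is at most $n\sum\mu_j^9w_j^\sigma$, and the duration is $\lesssim\tau_0\sum\mu_j^{10}w_j$. These are $o(n)$ and $o(\tau_0)$ if $w_*$ is a sufficiently large negative power of $L$. At the final time,
\begin{equation}\label{fin}
\|\rho-DR^{\rm dep}\|_{s+2,\omega}\lesssim K^{-1/5}.
\end{equation}

\textit{Step 6: We identify the coarse force.}
Realize the model by Lemma \ref{l:track}. Set $\hat\theta:=O+P\rho$ and $\vartheta:=\tilde\theta-\hat\theta=(1-P)\rho+z$, and put
\[
F:=\hat\theta(t)-\hat\theta(0)+\int_0^t\big(B(\hat\theta)+\nu\La\hat\theta\big).
\]
Tested against smooth functions, $\rho_i$ is at all times $\lesssim K^{1/4}+C_1w_*^2$, and hence $o(C_1)$. By \eqref{O},
\[
F=P(\rho+W)+\int_0^t\big[(u[P\rho]-b)\cdot\nabla O+u[\hat\theta]\cdot\nabla P\rho-P(\mathcal M-\nu\La\rho)\big].
\]
The field $u[P\rho]-b$ is smooth and decays rapidly away from the rings. Hence
\begin{equation}\label{F}
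\|F-P\rho\|_{s+1,\omega}\lesssim K^{2/3}\tau_0=K^{-5/6}.
\end{equation}
By Lemma \ref{l:stress}(b), this controls the stress of $(1-P')F$.

For $P'F$ we use the equation for $\tilde\theta$ instead. Let $\mathsf g=\hat\theta+\vartheta/2$. By Lemma \ref{l:stress}(c), up to $D$ of a negligible stress,
\[
P'F=\sum_iP'f_i,\qquad f_i:=DS_i^\circ-\int_0^t\B((1-P)\rho_i,\mathsf g).
\]
Each $P'f_i$ is a balanced Schwartz function.

Substitute \eqref{model} for $DS_i^\circ$. The terms $B(\rho_i)$ cancel. Every remaining flux decays rapidly away from $x_i$. Apart from negligible terms, it is the product of a factor $\lesssim K^{1/3}$ and a factor of local $L^1$ norm $\lesssim K$. Therefore $P'(f_i-\rho_i)\lesssim K^{4/3}\tau_0=K^{-1/6}$ in the Schwartz seminorms that we need.

Lemma \ref{l:stress}(a) now gives $F=D\hat S$ with $|\hat S|\le o(C_1)\,\omega$, so that $\hat\theta=\Phi^{\hat S}$. At the final time, the same lemma with \eqref{fin} and \eqref{F} gives $F+\vartheta=D(R^{\rm dep}+E)$ with $\e_E\lesssim K^{-1/6}\omega$. \qed

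\section{Proof of Proposition \ref{p:ind}}\label{s:ind}
Let $\Theta$, $R$, $\gamma$ and $\V$ be as in $(\mathcal P_J)$, and write $\e=\e_R$. We construct stresses $R=R_0,R_1,\dots,0$, whose number is $\lesssim1$, and times $t_j$. At time $t_j$ the state is
\begin{equation}\label{inv}
\Phi^S(\Theta)(t_j)+D(R_j+E_j),\qquad S(t_j)=0,\qquad\e_{E_j}\lesssim K^{-1/6}\e .
\end{equation}
For $j\ge1$ the stresses will satisfy $\|R_j\|_{s+4,\e}\lesssim1$.

A \emph{transition} from $R_j$ to $R_{j+1}$ is a move with background $\Phi^S(\Theta)(t_j)+DR_{j+1}$ and target $R_j-R_{j+1}+E_j$. Its scale $r$ will satisfy $1/r\lesssim1$. If $S'$ is its leak, the visible solution is forced by $\hat S=R_{j+1}+S'$. Lemma \ref{l:coarse} then extends $S$ and restores \eqref{inv}, with a new error whose bound does not depend on $j$. The contributions of the $E_j$ to all the quantities below are smaller by a power of $K$, and we omit them.

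We call a list of transitions \emph{cheap} if
\begin{itemize}
\item its total price is at most $\V/100$;
\item its total duration is at most $\tau_0\gamma^{1/3}/100$;
\item its loads are at most $(\V+\V_0\gamma^{1/3})/100$;
\item its leaks satisfy $|PS'|\le C_1\e/2$.
\end{itemize}
We choose constants $r_1,r_2,\gamma_1$, then a bump $G$ and a grid, and then $d$.

\textit{Step 1: We smooth the target.}
Let $R_1=\phi_{r_1}*R$. At scale $r_1$ and at a fixed amplitude, $R-R_1$ has envelope at most $Cr_1^s\e(r_1\,\cdot)$. By \eqref{move}, this transition is cheap if $r_1$ is small.

\textit{Step 2: A stress which is small at a fine scale is cheap to remove.}
Suppose that at amplitude $a$ and scale $r$ a stress has local $C^{s+4}$ norms at most $\min\{1,\lambda\e(r\,\cdot)\}$. Cut it smoothly into vertical strips of width $r$. Group the strips according to their index modulo $\lceil r^{-1/4}\rceil$, and remove one group in each transition. Each group occupies a fraction $O(r^{1/4})$ of every unit square. By \eqref{move},
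\begin{align*}
\text{total price}&\le Car^\sigma\lambda^p\,\V,&\text{load}&\le Ca^2\big(r^{1/4}\lambda^p\V+r^2\lambda^{1/3}\V_0\gamma^{1/3}\big),\\
\text{total duration}&\le Cr^{3/4}\lambda^{1/3}\tau_0\gamma^{1/3},&|PS'|&\le Car^{9/4}\lambda\,C_1\e .
\end{align*}
Recall that $p=\sigma/10\le1/10$. The list is therefore cheap for small $r$ in each of two cases:
\begin{itemize}
\item[(A)] $a$ is bounded and $\lambda\le C'r^{-2}$;
\item[(B)] $a=r^{-p}$ and $\lambda$ is bounded.
\end{itemize}
By (A), we can fix $r_2$ and then $\gamma_1$ so that the following holds. Any stress with local $C^{s+4}$ norms at most $C(r_1)\min\{\e,\gamma_1\}$ is cheap to remove. If $\gamma\le\gamma_1$, we go directly to the last paragraph of Step 5.

\textit{Step 3: We decompose the large part into rings.}
There are at most $C\gamma_1^{-p}\V$ unit squares on which $\e$ exceeds $\gamma_1$. Let
\[
G:=\int\mathsf c(I_0)\,G_{I_0}\,dI_0,
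\]
where $\mathsf c\ge0$ is smooth, non-zero and compactly supported in a short interval of small positive numbers. Then $G$ is a smooth bump with small support and positive integral.

We cut $R_1$ by a partition of unity, and approximate its pieces on the large squares by Riemann sums of their convolutions with $G/\int G$. This gives
\[
R_1=R^{\rm small}+\sum_y\mathsf A_yG(\cdot-y).
\]
Here $R^{\rm small}$ is as at the end of Step 2, and $y$ runs over the points of a fixed grid near the large squares. The grid is a finite union of translates of $\mathbb Z^2$. In the rest of the proof, constants $C'$ may depend on these choices, but not on $d$.

Let $G^d:=d\sum_j\mathsf c(jd)G_{jd}$. Then $|G^d-G|\le C'd^2$. Hence $\sum\mathsf A_y(G-\phi_d*G^d)(\cdot-y)$ is cheap to remove by case (B), with $r=d$. It remains to subtract at most $C'/d$ families of the form
\[
\phi_d*\sum_i\mathsf A_iG_{I_0}(\cdot-x_i),\qquad|\mathsf A_i|\le C'd,
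\]
each with $n\le C'\V$ centres in one translate of $\mathbb Z^2$. For each family $\omega\le C'\e$. Between two families, the background has $\X$-norm at most $C'\log\frac1d$ at scale $d$.

\textit{Step 4: We subtract one family.}
As in Step 1 of the proof of Proposition \ref{p:round}, there is a stress $R^{\rm dig}$ such that subtracting $DR^{\rm dig}$ makes the background vanish in the moats. It is supported within $C'd$ of the circles, is smooth at scale $d$, and has size $C'd^2\log\frac1d$. We subtract it by one move at scale $d$.

The resulting state is $\lesssim K^{-5/6}$ in $C^{s+1}$ in slightly narrower moats. We apply Proposition \ref{p:round} to it, with the matrices $-\mathsf A_i$. Lemma \ref{l:coarse}, applied once to these two stages together, restores \eqref{inv}. The family is now subtracted with $\phi_{w_*}$ in place of $\phi_d$.

For $w=w_*,2w_*,\dots,d/2$ we replace $\phi_w$ by $\phi_{2w}$, treating the rings in $d/w$ groups of nearly equal cardinality. Since $G_{I_0}$ is piecewise quadratic, these targets are supported within $2w$ of the circles. They have size at most $C'dw$. Finally we add back $R^{\rm dig}$.

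All these moves, including the two with $w=d$, are made at scale $w$ and amplitude $d^{1-p}/w$. For small $d$ their rescaled backgrounds and targets are bounded by $1$. A target occupies at most $C'/w$ rescaled squares per ring. Summing \eqref{move} over $w$ and over the $C'/d$ families gives
\begin{align*}
\text{total price}&\le C'd^{\sigma-p}\V,&\text{load}&\le C'd^{1-2p}(\V+\V_0),\\
\text{total duration}&\le C'd^p\tau_0,&|PS'|&\le C'd\,C_1\e .
\end{align*}
Since $\gamma\ge\gamma_1$, this list is cheap for small $d$. With $d$ fixed, the applications of Proposition \ref{p:round} are cheap for small $\eps$.

\textit{Step 5: Conclusion.}
After all the families, we remove the Riemann sum error as in Step 3.

We then remove $R^{\rm small}$, which is all of $R_1$ when $\gamma\le\gamma_1$. The state is now $\Phi^S(\Theta)+DE$. We erase $E$ by a last move, at amplitude $C_0$ and scale $1$. Its leak is band-limited and is appended to $S$.

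We have $|S|\le C_1\e$, because $|PR_j|\lesssim\e$ and $|PS'|\le C_1\e/2$. This justifies the use of \eqref{loc} throughout. The total duration is at most $\tau_0\gamma^{1/3}$. Lemma \ref{l:book} now gives $(\mathcal P_J)$. \qed

\section{Proof of the main results}\label{s:end}
\begin{proof}[Proof of Theorem \ref{thm:control}]
Write $f=DR$ by Lemma \ref{l:stress}(a). Working at a fixed large amplitude, we may assume $\e_R\le1$. Let $\theta_J$ and $S_J$ be given by $(\mathcal P_J)$, and continue them classically, with $S_J=0$, up to $\tau:=\tau_0$. Put $\Xi_J:=\Phi^{S_J}(\Theta)-DS_J$ and $v_J:=\theta_J-\Xi_J$.

The function $\Xi_J$ solves a transport-diffusion equation with divergence-free drift. Its source is at most $CC_1^2\|\e_R\|_{L^2}$ in $L^2$. Hence $\mathcal E_{\Xi_J}^{1/2}\le\|\Theta\|_{L^2}+\delta$ for $\eps$ small. By \eqref{loc}, $\|\Xi_J-\Theta\|_\infty\le\delta$. The $\Xi_J$ are bounded in $\X$ and in $H^3$, and are uniformly Lipschitz in time with values in $L^2$.

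By \eqref{height}, the $v_J$ take values in a fixed compact subset of $L^2$. By \eqref{cost}, they are bounded in $L^2_t\dot H^\alpha$, and the jumps of $\theta_J$ add up to $O(2^{-J})$ in $H^{-4}$.

Along a subsequence, $\Xi_J\to\Xi$ locally uniformly and $v_J\to v$ in $L^2$, uniformly in time. Both limits are continuous in $L^2$. The velocities converge weakly in $L^2$. So $\theta=\Xi+v$ is a weak solution without jumps, and all the bounds pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the statement starting from any state $\theta_0\in\X$ at time $t_0$. Fix a balanced $f\in C_c^\infty$ with $\|f\|_\X\le\frac12$ and $f(0)>0$. Fix the constants of Theorem \ref{thm:control} for $-f$, with $f(0)/2$ in place of $\delta$.

Given a state $\theta_j\in\X$, let $a$ be large and $r=a^{-2}$, and set
\[
\Theta:=a^{-1}\theta_j(x_0+r\,\cdot)+f .
\]
Then $\|\Theta\|_\X\le1$, and the rescaled viscosity $r^\sigma/a$ is at most $\nu_0$. Theorem \ref{thm:control} gives a solution of \eqref{sqg} which leads from $\theta_j$, in a time at most $r/a$, to a state in $\X$. The value of that state at $x_0$ is at least $af(0)/2-\|\theta_j\|_\infty$. Meanwhile $\mathcal E_\theta^{1/2}$ grows by at most $Car=C/a$.

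We continue classically for a short time, during which the value at $x_0$ stays large, and call the result $\theta_{j+1}$. We choose the amplitudes to grow fast enough, and the classical intervals to be short enough. The times then converge to some $t_*<t_0+\delta$, the energy bound holds, and $\theta$ is essentially unbounded near $(x_0,t_*)$.

By the equation, $\theta(t)$ has a weak limit in $L^2$ as $t\uparrow t_*$. We continue from it by a solution of \cite{Res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Apply Theorem \ref{thm:control} with $\Theta=0$ and $f\ne0$. Then $\mathcal E_\theta(\tau)^{1/2}\le\delta+\sqrt{2\nu A}$, which is less than $\|f\|_{L^2}$ for small $\delta$ and $\nu$. The function $\mathcal E_\theta$ is continuous, so it attains its maximum at some $t_1<\tau$.

Take $\theta(t_1)$ as the initial datum, and rescale the viscosity to $1$. The solution obeys the energy inequality, and the inequality is strict at the final time. The state at that time belongs to $\X$. We continue as in the previous proof, with $\delta$ smaller than the remaining margin.
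\end{proof}

\appendix
\section{The profile of the rings}\label{a:prof}
Let $(y_j)=(-2,-1,1,2)$ and $(c_j)=(1,-2,2,-1)$. For a small $\epsilon_1>0$, define $\Gamma$ by
\[
\Gamma'(y)=\sum_jc_j\,\epsilon_1^{-1}\chi_0\big((y-y_j)/\epsilon_1\big),\qquad\Gamma(-\infty)=0 .
\]
Since $\sum c_j=\sum c_jy_j=0$, the function $\Gamma$ is even, compactly supported and of mean zero. Let $e=1$ on the two outer intervals and $e=-1$ on the two inner ones. Then $e\in\mathcal W$ and $\int y\Gamma'e=-8$.

On the $j$-th interval, $-\pi\mathcal L$ is multiplication by the smooth non-vanishing function $c_j\log\epsilon_1+O(1)$, plus an operator which gains almost one derivative. So the map $\eta\mapsto(\mathbb P\mathcal L\eta,\int\Gamma'\eta)$ is Fredholm of index zero. If it is injective, its inverse is tame.

Suppose that it has a kernel for a sequence $\epsilon_1\to0$, and take $\eta$ in the kernel with $\|\eta\|_\infty=1$. Since $\int\Gamma'\mathcal L\eta=0$, the function $\mathcal L\eta$ is constant. Let $\eta_j$ be the average of $\eta$ on the $j$-th interval, with weight $\Gamma'$. There we have
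\[
-\pi\mathcal L\eta=c_j\log\epsilon_1\,(\eta-\eta_j)+O(1),
\]
so $\eta-\eta_j\to0$. Average over each interval; the self-interaction cancels by antisymmetry. In the limit we obtain a non-zero vector $(\eta_j)$ with $\sum\eta_j=\sum c_j\eta_j=0$, for which
\[
\sum_{j'\ne j}c_{j'}\log|y_j-y_{j'}|\,(\eta_j-\eta_{j'})\quad\text{does not depend on }j .
\]
The even and odd parts decouple.
\begin{itemize}
\item For an even vector, the sums for $j=1$ and $j=4$ are $\pm2\log3\,(\eta_1-\eta_2)$. So the vector is constant, and hence zero.
\item For an odd vector, $\sum c_j\eta_j=0$ gives $\eta_4=2\eta_3$. The sums for $j=1$ and $j=2$ are $(8\log2-6\log3)\eta_3$ and $(3\log3-4\log2)\eta_3$. Since $16\ne27$, they agree only if $\eta_3=0$.
\end{itemize}
This is a contradiction, so the map is injective for small $\epsilon_1$.

\section{Energy solutions are bounded for $\alpha\ge\frac12$}\label{a:crit}
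Let $\theta$ be an energy solution, and let $t>0$ and $f_1\in C_c^\infty$. By mollifying $u$ and passing to the limit, we find a weakly continuous solution of
\[
\partial_tf+u\cdot\nabla f-\La f=0\quad\text{on }[0,t],\qquad f(t)=f_1 .
\]
It satisfies $\|f\|_\infty\le\|f_1\|_\infty$ and, by Nash's inequality, $\|f(0)\|_{L^2}\le Ct^{-1/(2\alpha)}\|f_1\|_{L^1}$.

Denote by a subscript $\ell$ the mollification in space at scale $\ell$. Then
\[
\frac d{dt}\int\theta_\ell f_\ell=\int\big((u\theta)_\ell-u_\ell\theta_\ell\big)\cdot\nabla f_\ell+\int\big((uf)_\ell-u_\ell f_\ell\big)\cdot\nabla\theta_\ell .
\]
By the commutator identity of \cite{CET}, the time integral of the right side is at most
\[
C\|f_1\|_\infty\,\ell^{-1}\sup_{|y|\le\ell}\|\theta(\cdot+y)-\theta\|_{L^2_{t,x}}^2 .
\]
This tends to zero with $\ell$, because $\theta\in L^2((0,t),H^{1/2})$. Thus $\int\theta(t)f_1=\int\theta(0)f(0)$, and \eqref{linf} follows.

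\end{document}
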